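\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sg}{\mathbb{S}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\I}{{\rm i}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\dd}[1]{\frac{d#1}{2\pi\I}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\alt}{alt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Multi-time distributions in half-space last passage percolation\\ and the half-space Airy stat field}
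\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the joint distribution of exponential half-space last passage times at several different times. The initial condition can be deterministic, or any member of the two-parameter stationary family. The answer is a contour integral of one Fredholm Pfaffian, in which the initial condition enters through a single function of two variables. Under critical scaling we obtain a two-parameter space-time field, which contains the half-space Airy stat process of Betea--Ferrari--Occelli as one time slice. We also obtain the multi-time distribution of the half-space KPZ fixed point started from any upper semicontinuous function of at most linear growth.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.} Half-space last passage percolation (LPP) is a solvable model of Kardar--Parisi--Zhang (KPZ) growth next to a wall. Baik and Rains found its one-point fluctuations~\cite{BR}, and its law along space-like paths is described by Pfaffian Schur processes~\cite{SI,BoR,BBCS,BBNV}. Betea, Ferrari and Occelli treated the product stationary initial condition~\cite{BFO20,BFO}. In~\cite{BFO} they computed the joint law of the passage times to points on one vertical line, and its critical limit, the half-space Airy stat process.

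Two directions have been pursued since. The first concerns stationary measures. Barraquand and Corwin~\cite{BC} showed that the product measure belongs to a two-parameter family; for geometric weights this family exhausts the extremal stationary measures~\cite{DSY}. Outside the product case, the one-point law on the diagonal was computed by Zeng~\cite{Ze} with a random shift of the initial height, and by Occelli and Zeng~\cite{OZ} without it. Off-diagonal and multipoint laws are left open in~\cite{OZ}. The second direction concerns deterministic initial data. Zhang~\cite{Zh} found the one-time multipoint law of half-space TASEP and of the half-space KPZ fixed point; see also~\cite{GMRW,CZ}. Building on this, Dauvergne and Zhang~\cite{DZ} constructed the half-space directed landscape.

All these distribution formulas are for a single time. The two-time covariance has been studied by comparison arguments~\cite{FO}, but we know of no multi-time formula for a half-space model. In full space such formulas are due to Johansson~\cite{Jo}, Johansson--Rahman~\cite{JR} and Liu~\cite{Liu}, and on the ring to Baik--Liu~\cite{BL}. Liao and Liu~\cite{LL} covered compactly supported initial data; see~\cite[Section~1.2]{LLY} for a current list.

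\paragraph{Main contribution.} We find the multi-time distribution in half-space. Theorem~\ref{thm:finite} is a finite-size formula for any increasing chain of endpoints, for the whole stationary family and for deterministic data. Theorem~\ref{thm:limit} gives its critical limit at an arbitrary finite set of space-time points. The main theorems of~\cite{BFO} concern the case of equal times and the product measure. For the other stationary measures, our formula appears to be new even for one point off the diagonal. Theorem~\ref{thm:fp} gives the multi-time law of the half-space KPZ fixed point for every upper semicontinuous initial condition of at most linear growth, with no assumption on its support.

\paragraph{Method.} We replace the partitions of the Pfaffian Schur process by signatures whose length grows by one at each step. The skew Cauchy and Littlewood identities then become translation invariant. They converge only for negative rates, so we work there and continue analytically. (Identities of this type for signatures were used on a strip in~\cite{BCY}.) A constraint on one passage time becomes a bound on the number of particles in a half-line, and an auxiliary contour integral makes this bound multiplicative. This device comes from~\cite{Jo,JR}. The outcome is a finite Pfaffian, which a change of variables turns into a Fredholm Pfaffian. Deterministic data are encoded by a hitting time, as in~\cite{MQR,LL}. Stationary data are encoded by a rational function, so the shift argument of~\cite{BFO20,BFO} is not needed.

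\paragraph{Outline.} Section~\ref{sec:results} contains the model and the three theorems, which are proved in Sections~\ref{sec:finite}, \ref{sec:asym} and~\ref{sec:fp}. Appendix~\ref{app:pf} recalls facts on Pfaffians. Appendices~\ref{app:geom} and~\ref{app:exp} derive the finite Pfaffian, first for geometric and then for exponential weights. Appendix~\ref{app:tight} shows that the limiting field is well defined.

\paragraph{Notations.} Closed contours are counterclockwise, and $\oint_a$ is an integral over a small circle around $a$. We write $\jb{z}=1+|z|$, and $\Exp(a)$ for the exponential law of rate $a$. Transposes are bilinear, without complex conjugation. In estimates, $C$ and $c$ are positive constants which may change from line to line.

\section{Model and main results}\label{sec:results}

\subsection{Last passage percolation and its initial conditions}

Fix $\alpha>-1/2$. Let $\omega_{i,j}$, $1\le j\le i$, be independent, with law $\Exp(\frac12+\alpha)$ if $i=j$ and $\Exp(1)$ otherwise. Given an independent initial condition $(H_i)_{i\ge1}$, set $L_{i,0}=H_i$ and
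\begin{equation}
L_{j,j}=\omega_{j,j}+L_{j,j-1},\qquad L_{i,j}=\omega_{i,j}+\max\{L_{i-1,j},L_{i,j-1}\}\quad(i>j\ge1).
\end{equation}
We consider two kinds of initial conditions.

\paragraph{(S) Stationary data.} Fix $\beta\le\alpha$ with $|\beta|<1/2$. Take independent $E_i\sim\Exp(\frac12+\beta)$, $E_i'\sim\Exp(\frac12-\beta)$ and $Y\sim\Exp(\alpha-\beta)$, with $Y=\infty$ if $\beta=\alpha$. Put $H_0=0$ and
\begin{equation}\label{eq:stat}
X_i=\max\{0,E_1+\dots+E_i-Y\},\qquad H_i=\max\{H_{i-1},X_i\}+E_i'.
\end{equation}
For $\beta\le\min\{0,\alpha\}$ these are the stationary measures of~\cite[Section~3]{BC}: the law of $(L_{j+i,j}-L_{j,j})_{i\ge1}$ does not depend on $j$. For $\beta=\alpha$ we get the model of~\cite{BFO}, whose $L_{i+1,j+1}$ is our $L_{i,j}$.

\paragraph{(D) Deterministic data.} Here $H_1\in\R$ and $H_i\in\R\cup\{-\infty\}$ are arbitrary. In this case we put $\beta=0$ in all formulas.

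\subsection{Finite-time multipoint distribution}\label{sec:resfinite}

Fix $m\ge1$ and points $(i_k,j_k)$ with
\[
1\le j_k\le i_k,\qquad i_1\le\dots\le i_m=:n,\qquad j_1\le\dots\le j_m .
\]
Let $s_0=0$ in case (S) and $s_0=\max_{i\le n}H_i$ in case (D), and fix $s_0<s_1<\dots<s_m$. Ordering $s_1,\dots,s_m$ is no restriction, because passage times increase along the chain. Set $i_0=j_0=0$, $q_0=1$ and
\begin{equation}
q_k(z)=e^{s_kz}\,\frac{(1-2z)^{i_k}}{(1+2z)^{j_k}},\qquad 1\le k\le m.
\end{equation}

\paragraph{The initial condition.} In case (S) let
\begin{equation}\label{eq:GS}
\mathsf G(z,\xi)=\frac{g(z)}{g(\xi)}\,\frac1{z-\xi},\qquad g(z)=\frac{z+\alpha}{z^2-\beta^2}.
\end{equation}
In case (D) let $R_r$ be a random walk with $\Exp(\frac12)$ steps and $R_0=x$. Let $\tau$ be the first $r\in\{0,\dots,n-1\}$ with $R_r\le H_{r+1}$, and $\tau=\infty$ if there is none. For $\Re z<\Re\xi$ set
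\begin{equation}\label{eq:GD}
\mathsf G(z,\xi)=-\int_\R e^{-zx}\phi_\xi(x)\,dx,\qquad \phi_\xi(x)=\E_x\big[e^{\xi R_\tau}(1-2\xi)^\tau;\ \tau<\infty\big].
\end{equation}

\paragraph{The contours.} Choose $\kappa$ with $\max\{-\alpha,|\beta|\}<\kappa<\frac12$. Let $\Gamma$ be the upward imaginary axis, with the segment $[-\I\kappa,\I\kappa]$ replaced by the left half of the circle $|z|=\kappa$. Choose radii
\[
|\beta|<\kappa_1<\dots<\kappa_m<\kappa,\qquad 0<r^+_{m-1}<\dots<r^+_0<r^-_1<\dots<r^-_m<\tfrac12-\kappa,
\]
and put
\[
\Sigma^+_k=\{|\zeta-\tfrac12|=r_k^+\}\quad(0\le k<m),\qquad
\Sigma^-_k=\{|\zeta+\tfrac12|=r_k^-\}\cup\{|\zeta|=\kappa_k\}\quad(1\le k\le m).
\]
Let $\Sigma$ be the disjoint union of these contours, with measure $d\zeta/2\pi\I$. Its points are written $p=(k,\zeta)$ and $p'=(l,\zeta')$.

\paragraph{The kernel.} Let $\theta_1,\dots,\theta_{m-1}$ be nonzero complex numbers, and set $\theta_m=0$ and $\theta_0^{-1}=0$. Define
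\[
\gamma_p=\begin{cases}\theta_k-1,&p\in\Sigma_k^-,\\ \theta_k^{-1}-1,&p\in\Sigma_k^+,\end{cases}
\qquad
G_p(z)=\begin{cases}\mathsf G(z,\zeta),&k=0,\\ \dfrac1{q_k(z)(z-\zeta)},&k\ge1,\end{cases}
\]
and
\begin{equation}\label{eq:entries}
\begin{aligned}
\mathsf M(p,p')&=\gamma_p\,q_k(\zeta)\,G_{p'}(\zeta)&&\text{if }p\in\Sigma_k^-,\ l<k,\ \text{ or }\ p\in\Sigma_k^+,\ l>k,\\
\mathsf D(p,p')&=\gamma_p\gamma_{p'}\,\frac{\alpha^2-\zeta^2}{2\zeta}\,\frac{q_k(\zeta)q_l(-\zeta)}{\zeta+\zeta'}=-\mathsf D(p',p)&&\text{if }p\in\Sigma_k^+,\ p'\in\Sigma_l^-,\ j_l>i_k,\\
\mathsf E(p,p')&=\int_\Gamma\dd z\,\frac{G_p(z)G_{p'}(-z)-G_{p'}(z)G_p(-z)}{\alpha-z}&&\text{for all }p,p'.
\end{aligned}
\end{equation}
On all other pairs $\mathsf M$ and $\mathsf D$ vanish. Finally let
\begin{equation}\label{eq:K}
\mathsf K(p,p')=\begin{pmatrix}\mathsf D(p,p')&\mathsf M(p,p')\\-\mathsf M(p',p)&\mathsf E(p,p')\end{pmatrix}.
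\end{equation}
From now on, every $\theta_k$ is integrated over the circle $|\theta_k|=\frac12$.

\begin{thm}\label{thm:finite}
In both cases {\rm(S)} and {\rm(D)},
\begin{equation}\label{eq:finite}
\Pb\Big(\bigcap_{k=1}^m\{L_{i_k,j_k}\le s_k\}\Big)=\oint\prod_{k=1}^{m-1}\frac{d\theta_k}{2\pi\I\,\theta_k(1-\theta_k)}\ \pf(J-\mathsf K)_{L^2(\Sigma)}.
\end{equation}
\end{thm}

\begin{rem}
For $m=n=1$ and $H_1=0$, only the terms of order $0$ and $2$ of the Fredholm series survive. They give $1-e^{-s_1}-e^{-s_1/2}(e^{-\alpha s_1}-e^{-s_1/2})=1-e^{-(1/2+\alpha)s_1}$, the law of $\omega_{1,1}$.
\end{rem}

\subsection{Asymptotic multipoint distribution}\label{sec:reslimit}

\paragraph{Scaling limit.} Take $m$ distinct points $(t_k,u_k)$ with $t_k>0$ and $u_k\ge0$. Label them so that $t_k\le t_{k+1}$, with $u_k>u_{k+1}$ whenever $t_k=t_{k+1}$, and set $t_0=u_0=0$. We use the scaling of~\cite{BFO}. With $\sigma=2^{4/3}N^{1/3}$ and $\ell_N=2^{5/3}N^{2/3}$, let
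\begin{equation}\label{eq:scaling}
\alpha=\delta/\sigma,\quad\beta=\eta/\sigma,\quad i_k=t_kN+O(1),\quad i_k-j_k=u_k\ell_N+O(1),\quad s_k=2(i_k+j_k)+S_k\sigma,
\end{equation}
where $j_k\le i_k$, and $i_k=i_l$ if $t_k=t_l$. Here $\delta,S_k\in\R$, with $\eta\le\delta$ in case (S) and $\eta=0$ in case (D).

In case (D) the data depend on $N$. Put $\hh_N(r/\ell_N)=(H_{r+1}-2r)/\sigma$ for integers $r\ge0$, and $\hh_N=-\infty$ elsewhere. We assume that $\hh_N=-\infty$ outside a fixed interval $[0,U]$. We also assume that $\hh_N$ converges to an upper semicontinuous $\hh:[0,\infty)\to[-\infty,\infty)$, $\hh\not\equiv-\infty$, in the following sense: for each $v$,
\begin{equation}\label{eq:UC}
\limsup_N\hh_N(v_N)\le\hh(v)\ \text{ for all }v_N\to v,\qquad \lim_N\hh_N(v_N)=\hh(v)\ \text{ for some }v_N\to v.
\end{equation}

\paragraph{Definition of the main ingredients.} The limit kernel $\mathcal K$ is given by \eqref{eq:entries}--\eqref{eq:K} with the following changes. We replace $(\alpha,\beta)$ by $(\delta,\eta)$, the condition $j_l>i_k$ by $t_l>t_k$, and $q_k$ for $k\ge1$ by
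\begin{equation}
q_k(\zeta)=\exp\big(-\tfrac13t_k\zeta^3-u_k\zeta^2+S_k\zeta\big).
\end{equation}
The function $\mathsf G$ is replaced by $\mathcal G$. In case (S) this is \eqref{eq:GS} with $g(z)=(z+\delta)/(z^2-\eta^2)$. In case (D),
\begin{equation}\label{eq:Glim}
\mathcal G(z,\xi)=-\int_\R e^{-zx}\,\E_x\big[e^{\xi\mathbf B(\tau)-\xi^2\tau};\ \tau<\infty\big]dx,\qquad\tau=\inf\{v\ge0:\mathbf B(v)\le\hh(v)\},
\end{equation}
where $\mathbf B$ is a Brownian motion started at $x$, with variance $2v$ at time $v$.

Choose $\kappa>\max\{-\delta,|\eta|\}$ and $|\eta|<\kappa_1<\dots<\kappa_m<\kappa$, and define $\Gamma$ as before. Let $A$ be large enough in terms of $\kappa$ and the points $(t_k,u_k)$. The contour $\Sigma_k^-$ is the union of the circle $|\zeta|=\kappa_k$ and the upward line $\Re\zeta=-A+k$. The contour $\Sigma_k^+$ is the wedge $\{2A+k+re^{\pm\I\pi/5}:r\ge0\}$, oriented downwards.

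\begin{thm}\label{thm:limit}
In both cases {\rm(S)} and {\rm(D)}, under the assumptions above,
\begin{equation}\label{eq:limit}
\lim_{N\to\infty}\Pb\Big(\bigcap_{k=1}^m\Big\{\frac{L_{i_k,j_k}-2(i_k+j_k)}{2^{4/3}N^{1/3}}\le S_k\Big\}\Big)
=\oint\prod_{k=1}^{m-1}\frac{d\theta_k}{2\pi\I\,\theta_k(1-\theta_k)}\ \pf(J-\mathcal K)_{L^2(\Sigma)}.
\end{equation}
The Fredholm series converges absolutely.
\end{thm}

\begin{defin}\label{def:field}
For $\eta\le\delta$, the \emph{half-space Airy stat field} $\mathcal A^{\delta,\eta}(t,u)$, $t>0$, $u\ge0$, is the random field whose finite-dimensional distributions are given by \eqref{eq:limit} in case (S).
\end{defin}

Appendix~\ref{app:tight} justifies this definition. The process $\mathcal A^{\delta,\delta}(1,\cdot)$ is the half-space Airy stat process of~\cite{BFO}, since both are limits of the same random vectors.

\subsection{The half-space KPZ fixed point}

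We use the following result of Dauvergne and Zhang~\cite[Theorem~1.1]{DZ}. Let $\alpha=\delta/\sigma$, let $X(\cdot\,;\cdot)$ denote point-to-point half-space passage times, and put $(u,t)_N=(\lfloor tN+u\ell_N\rfloor,\lfloor tN\rfloor)$. Then
\begin{equation}\label{eq:DZ}
\sigma^{-1}\big[X((v,s)_N;(u,t)_N)-4N(t-s)-2\ell_N(u-v)\big]\longrightarrow\mathcal L^{-\delta}(v,s;u,t)
\end{equation}
in law, uniformly on compact subsets of $\{u,v\ge0,\ s<t\}$. The limit is a continuous random function, the half-space directed landscape. The half-space KPZ fixed point started from $\hh$ is
\[
\hh(t,u)=\sup_{v\ge0}\{\hh(v)+\mathcal L^{-\delta}(v,0;u,t)\}.
\]

\begin{thm}\label{thm:fp}
Let $\delta\in\R$. Let $\hh\not\equiv-\infty$ be upper semicontinuous with $\hh(v)\le C_0(1+v)$ for some $C_0>0$, and take $A\ge C_0$ in the definition of the contours. Then \eqref{eq:Glim} converges absolutely for $\xi\in\Sigma_0^+$ and $|\Re z|<A$, and
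\[
\Pb\Big(\bigcap_{k=1}^m\{\hh(t_k,u_k)\le S_k\}\Big)=\oint\prod_{k=1}^{m-1}\frac{d\theta_k}{2\pi\I\,\theta_k(1-\theta_k)}\ \pf(J-\mathcal K)_{L^2(\Sigma)}.
\]
\end{thm}

For example, a narrow wedge at $v\ge0$ has $\mathcal G(z,\xi)=e^{v(z^2-\xi^2)}/(z-\xi)$, and the flat initial condition has $\mathcal G(z,\xi)=2\xi/(z^2-\xi^2)$.

\begin{rem}
Three things are not done here. At finite size we treat only chains of points, and in case (D) only thresholds above $\max_{i\le n}H_i$; neither restriction is present in Theorem~\ref{thm:fp}. We do not treat the boundary parameter $\delta=+\infty$. Finally, in the case covered by~\cite{BFO}, we have no direct algebraic proof that the two formulas agree.
\end{rem}

\section{Finite-size analysis: proof of Theorem~\ref{thm:finite}}\label{sec:finite}

Both sides of \eqref{eq:finite} are continuous in $\alpha$, so we assume $\alpha\ne\frac12$. In case (D), replacing $H$ by its running maximum changes neither $L_{i,j}$ for $j\ge1$ nor $\tau$. We therefore assume that $H$ is nondecreasing.

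\subsection{A finite Pfaffian}

For a meromorphic function $f$, let $\pi_+f$ be its principal part at $\frac12$. Let $\pi_-f$ be the sum of its principal parts on the set $\{-\frac12,\beta,-\beta\}$, and put $\pi=\pi_++\pi_-$. Let $\mathcal R_r$ be the span of $(z-\frac12)^{-1},\dots,(z-\frac12)^{-r}$, and $\mathcal R=\mathcal R_n$. For $w\in\mathcal R$ we write $\mathsf Gw$ for the meromorphic continuation of $\oint_{\Sigma_0^+}\dd\xi\,\mathsf G(z,\xi)w(\xi)$ from the left of $\Sigma_0^+$. For $1\le r\le n$ and $a=\frac12$ set
\begin{equation}\label{eq:basis}
\varphi^{(r)}(z)=\frac{g(z)}{g(a)}(z-a)^{-r}\ \text{ in case (S)},\qquad\varphi^{(r)}(z)=e^{-H_r(z-a)}(z-a)^{-r}\ \text{ in case (D)}.
\end{equation}
The functions $\pi_+\varphi^{(r)}$ form a basis of $\mathcal R$, unitriangular with respect to the defining one.

\begin{lem}\label{lem:G}
We have $\mathsf G\pi_+\varphi^{(r)}=\varphi^{(r)}$. In particular $\pi_+\mathsf Gw=w$ on $\mathcal R$.
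\end{lem}

\begin{proof}
Since $\mathsf G(z,\cdot)$ is analytic inside $\Sigma_0^+$, we may drop $\pi_+$ under the integral. Case (S) is then Cauchy's formula. In case (D) let $p_r$ be the density of a sum of $r$ steps of the walk, so that $p_r(y)=-\oint_{1/2}\dd\xi\,e^{-\xi y}(1-2\xi)^{-r}$ for $y>0$. On $\{\tau<r\}$ we have $R_\tau\le H_r$. Hence, for almost every $x$,
\[
-\oint_{1/2}\dd\xi\,\phi_\xi(x)\frac{e^{-H_r\xi}}{(1-2\xi)^r}=\E_x\big[p_{r-\tau}(H_r-R_\tau);\ \tau<r\big]=p_r(H_r-x).
\]
The last equality is the strong Markov property, because $R_r=H_r$ forces $\tau<r$. Now integrate against $e^{-zx}$.
\end{proof}

Given $e=(w_0,\chi)\in\mathcal R\oplus\mathcal R$, put $\varphi_0=\mathsf Gw_0$ and define for $1\le k\le m$
\begin{equation}\label{eq:rec}
w_k=(\theta_k-1)\big[\pi(q_k\varphi_{k-1})+\pi_-(q_k\chi)\big],\qquad\varphi_k=\varphi_{k-1}+w_k/q_k .
\end{equation}
Write $\varphi=\varphi_m$ and $\psi=\pi_+\varphi\in\mathcal R$. With $h(z)=2z/(\alpha^2-z^2)$, define antisymmetric forms by
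\begin{equation}\label{eq:forms}
\begin{aligned}
\Omega_0\big((\psi,\chi),(\psi',\chi')\big)&=\oint_{-1/2}\dd z\,\big[\chi(z)\psi'(-z)-\chi'(z)\psi(-z)\big]h(z),\\
\mathcal E(\varphi,\varphi')&=\int_\Gamma\dd z\,\frac{\varphi(z)\varphi'(-z)-\varphi'(z)\varphi(-z)}{\alpha-z},\\
\Omega(e,e')&=\Omega_0\big((\psi,\chi),(\psi',\chi')\big)+\mathcal E(\varphi,\varphi').
\end{aligned}
\end{equation}
Both $\Omega$ and $\Omega_0$ are forms on $\mathcal R\oplus\mathcal R$, and $\Omega_0$ is nondegenerate. The ratio of their Pfaffians does not depend on the basis. The following result is proved in Appendices~\ref{app:geom} and~\ref{app:exp}.

\begin{prop}\label{prop:pf}
We have
\[
\Pb\Big(\bigcap_{k=1}^m\{L_{i_k,j_k}\le s_k\}\Big)=\oint\prod_{k=1}^{m-1}\dd{\theta_k}\frac{\theta_k^{i_k-n-1}}{1-\theta_k}\ \frac{\pf\Omega}{\pf\Omega_0}.
\]
\end{prop}

\subsection{A change of variables}

We now use $(\psi,\chi)$ as coordinates in place of $(w_0,\chi)$. Let $W_k^+=\mathcal R_{n-i_k}$. Let $W_k^-$ be the space of rational functions vanishing at infinity with denominator $(z+\frac12)^{j_k}(z^2-\beta^2)$. Put
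\[
W^+=\bigoplus_{k=0}^{m-1}W_k^+,\qquad W^-=\bigoplus_{k=1}^mW_k^-,\qquad W=W^+\oplus W^-.
\]
For $w\in W$ write $w_k=w_k^++w_k^-$, $\hat w_0=\mathsf Gw_0$, and $\hat w_k=w_k/q_k$ for $k\ge1$. We regard $\mathcal E$ as a form on $W$ through $\varphi=\sum_k\hat w_k$. Define $\mathcal M:W\to W$ and $\mathcal S:\mathcal R\oplus\mathcal R\to W$ by
\begin{equation}
\begin{aligned}
(\mathcal Mw)_k^-&=(\theta_k-1)\,\pi_-\Big(q_k\sum_{l<k}\hat w_l\Big),&\qquad(\mathcal Mw)_k^+&=(\theta_k^{-1}-1)\,\pi_+\Big(q_k\sum_{l>k}\hat w_l\Big),\\
\mathcal S(\psi,\chi)_k^-&=(\theta_k-1)\,\pi_-(q_k\chi),&\mathcal S(\psi,\chi)_k^+&=(1-\theta_k^{-1})\,\pi_+(q_k\psi).
\end{aligned}
\end{equation}
Counting orders of poles shows that these maps, and the recursion \eqref{eq:rec}, take values in $W$. The blocks $\mathcal M^{++}$ and $\mathcal M^{--}$ are strictly triangular in $k$.

\begin{lem}\label{lem:change}
The vector $w$ defined by \eqref{eq:rec} satisfies $(I-\mathcal M)w=\mathcal S(\psi,\chi)$. The linear map $(w_0,\chi)\mapsto(\psi,\chi)$ has determinant $\det(I-\mathcal M)\prod_{k=1}^{m-1}\theta_k^{n-i_k}$.
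\end{lem}

\begin{proof}
The minus component of the equation is the minus component of \eqref{eq:rec}.

For $1\le l\le k$ the function $q_kw_l^-/q_l$ is analytic at $\frac12$. So the plus component of \eqref{eq:rec} does not involve $w^-$, and it determines $w^+=Vw_0$ for a linear map $V$. For the moment let $w^-\in W^-$ be \emph{arbitrary}. Put $\varphi_k=\sum_{l\le k}\hat w_l$, and write $\psi=\pi_+\varphi_m=Tw_0+T'w^-$. For $1\le k<m$ we have $\pi_+(q_k\varphi_k)=\theta_k\pi_+(q_k\varphi_{k-1})$, hence
\[
w_k^+=(1-\theta_k^{-1})\,\pi_+(q_k\varphi_k)=(1-\theta_k^{-1})\,\pi_+\Big(q_k\psi-q_k\sum_{l>k}\hat w_l\Big).
\]
For $k=0$ the same holds by Lemma~\ref{lem:G}. This is the plus component of the equation. As $w^-$ was arbitrary, it splits into
\[
(I-\mathcal M^{++})V=\mathcal S^+T,\qquad\mathcal M^{+-}=-\mathcal S^+T'.
\]

To compute the determinant we may set $\chi=0$. Then $w^-=(I-\mathcal M^{--})^{-1}\mathcal M^{-+}Vw_0$, so
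\[
\psi=\big[I+T'(I-\mathcal M^{--})^{-1}\mathcal M^{-+}(I-\mathcal M^{++})^{-1}\mathcal S^+\big]Tw_0 .
\]
Move $T'$ cyclically and use $\mathcal S^+T'=-\mathcal M^{+-}$. The Schur complement formula then shows that the bracket has determinant $\det(I-\mathcal M)$. Finally, $T$ is the composition of the maps $I+(\theta_k-1)P_k$, $1\le k<m$, where $P_k\psi=\pi_+(q_k^{-1}\pi_+(q_k\psi))$. Each $P_k$ is a projection on $\mathcal R$ of rank $n-i_k$.
\end{proof}

For a density $\rho$ on $\Sigma$, its \emph{Cauchy transform} $\mathcal C\rho$ is the family of functions $\oint_{\Sigma_k^\pm}\dd\zeta\frac{\rho(k,\zeta)}{z-\zeta}$, with $z$ outside $\Sigma_k^\pm$.

\begin{lem}\label{lem:D}
The tensor $\mathcal D=\mathcal S\,\Omega_0^{-1}\mathcal S^T\in W\otimes W$ is the Cauchy transform of $\mathsf D$ in both variables.
\end{lem}

\begin{proof}
Take bases $\chi_r$, $\psi_r$ of $\mathcal R$ with $\oint_{-1/2}\dd z\chi_r(z)\psi_{r'}(-z)h(z)=\delta_{rr'}$. Then
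\[
\mathcal D=\sum_r\big(\mathcal S(\psi_r,0)\otimes\mathcal S(0,\chi_r)-\mathcal S(0,\chi_r)\otimes\mathcal S(\psi_r,0)\big).
\]
Every $\psi\in\mathcal R$ satisfies $\psi(\xi)=-\oint_{-1/2}\dd z\frac{\psi(-z)}{\xi+z}$. Therefore $\sum_r\psi_r(\xi)\chi_r(z)$ agrees with $-1/(h(z)(\xi+z))$ up to $O((z+\frac12)^n)$. Since $j_l\le n$,
\begin{align*}
\sum_r\pi_+(q_k\psi_r)(x)\,\pi_-(q_l\chi_r)(y)&=-\oint_{1/2}\dd\xi\oint_{-1/2}\dd z\frac{q_k(\xi)q_l(z)}{(x-\xi)(y-z)h(z)(\xi+z)}\\
&=-\oint_{1/2}\dd\xi\frac{q_k(\xi)q_l(-\xi)}{h(\xi)(x-\xi)(y+\xi)} .
\end{align*}
Here $-z$ lies inside the $\xi$-contour; we took the residue at $\xi=-z$ and then renamed $-z$ as $\xi$. The last integral vanishes unless $j_l>i_k$. Since $-\Sigma_k^+$ lies inside $\Sigma_l^-$, we have $\frac1{y+\xi}=\oint_{\Sigma_l^-}\dd\zeta\frac1{(y-\zeta)(\xi+\zeta)}$. Multiplying by $(1-\theta_k^{-1})(\theta_l-1)$ gives the claim.
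\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

For a parameter $t$ put $\mathcal F_t=(I-t\mathcal M^T)^{-1}\,t\mathcal E\,(I-t\mathcal M)^{-1}$ and
\[
\Phi(t)=\det(I-t\mathcal M)\,\frac{\pf(\Omega_0+\mathcal S^T\mathcal F_t\mathcal S)}{\pf\Omega_0}.
\]
Then $\Phi(t)^2=\det(I-t\mathcal M)^2\det(I+\mathcal D\mathcal F_t)$. If $I-\mathcal M$ is invertible, Lemma~\ref{lem:change} gives
\begin{equation}\label{eq:ratio}
\frac{\pf\Omega}{\pf\Omega_0}=\Phi(1)\prod_{k=1}^{m-1}\theta_k^{n-i_k}.
\end{equation}

Let $\mathsf K_t$ be the kernel \eqref{eq:K} with $(\mathsf M,\mathsf E)$ replaced by $(t\mathsf M,t\mathsf E)$. For small $t$ define $\mathsf F_t$ from $\mathsf M$ and $\mathsf E$ in the same way as $\mathcal F_t$. By \eqref{eq:pfdet},
\begin{equation}\label{eq:twodet}
\pf(J-\mathsf K_t)^2=\det\begin{pmatrix}I-t\mathsf M^T&t\mathsf E\\-\mathsf D&I-t\mathsf M\end{pmatrix}=\det(I-t\mathsf M)^2\det(I+\mathsf D\mathsf F_t).
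\end{equation}
We claim that both determinants on the right can be computed on $W$.

By the nesting of the contours, $\mathsf M(p,p')$ and $\mathsf E(p,p')$ are analytic in $\zeta'$ inside its contour. They therefore act on a density only through its Cauchy transform. If $\mathcal C\rho,\mathcal C\rho'\in W$, then \eqref{eq:entries} gives $\mathcal C\mathsf M\rho=\mathcal M\mathcal C\rho$ and $\mathsf E(\rho,\rho')=\mathcal E(\mathcal C\rho,\mathcal C\rho')$. With Lemma~\ref{lem:D}, this shows that $\mathsf D\mathsf F_t$ and $\mathcal D\mathcal F_t$ have the same traces of all powers.

Next, $\mathsf M^{++}$ and $\mathsf M^{--}$ are strictly triangular in $k$, so every nonzero term in the trace of a power of $\mathsf M$ contains $\mathsf M^{-+}$. For \emph{every} density $\rho$ we have $\mathcal C\mathsf M^{-+}\rho\in W$, because the only poles of $\mathsf M^{-+}\rho$ inside $\Sigma_k^-$ come from $q_k/q_l$ and $g$. Hence $\mathsf M$ and $\mathcal M$ also have the same traces of all powers. This proves the claim.

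Thus $\pf(J-\mathsf K_t)^2=\Phi(t)^2$ for small $t$. Both functions equal $1$ at $t=0$, so $\pf(J-\mathsf K_t)=\Phi(t)$ for all $t$ by analytic continuation. By \eqref{eq:ratio},
\begin{equation}\label{eq:final}
\frac{\pf\Omega}{\pf\Omega_0}=\pf(J-\mathsf K)\prod_{k=1}^{m-1}\theta_k^{n-i_k}
\end{equation}
whenever $I-\mathcal M$ is invertible.

To remove this condition, replace $s_k$ by $s_k+kr$. The block of $\mathcal M$ from $l$ to $k$ is $O(r^Ce^{|\beta|r(k-l)})$ if $k>l$, and $O(r^Ce^{-r(l-k)/2})$ if $k<l$. After conjugation by $e^{\kappa rk}$ all blocks tend to $0$ as $r\to\infty$. So the entire function $r\mapsto\det(I-\mathcal M)$ tends to $1$, and its zeros are isolated. Both sides of \eqref{eq:final} are continuous in $r\ge0$, so \eqref{eq:final} always holds. Inserting it in Proposition~\ref{prop:pf} proves the theorem.\qed

\section{Asymptotic analysis: proof of Theorem~\ref{thm:limit}}\label{sec:asym}

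For large $N$ the scaling \eqref{eq:scaling} satisfies the hypotheses of Theorem~\ref{thm:finite}, and $j_l>i_k$ holds exactly when $t_l>t_k$. Divide all complex variables by $\sigma$. The kernel keeps its form, with $(\delta,\eta)$ in place of $(\alpha,\beta)$ and with
\[
q_k^N(\zeta)=q_k(\zeta/\sigma),\qquad\mathsf G^N(z,\xi)=\sigma^{-1}\mathsf G(z/\sigma,\xi/\sigma).
\]
The remaining powers of $\sigma$ cancel against the measure. By Taylor expansion, $q_k^N$ converges locally uniformly to the function $q_k$ of Section~\ref{sec:reslimit}.

For $y_0>0$ let $\Sigma(y_0)$ be the contour of Section~\ref{sec:reslimit}, with each vertical line cut at $|\Im\zeta|=y_0$ and continued by rays in the directions $e^{\pm2\pi\I/3}$.

\begin{lem}\label{lem:dom}
Suppose that the contours are at distance at least $c$ from one another and from $\pm\Gamma$, and that each $-\Sigma_k^+$ is at distance at least $c$ from each $\Sigma_l^-$. Let $\Lambda>0$ be a function on $\Sigma$, equal to $1$ off $\Sigma_0^+$. Assume:
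\begin{itemize}
\item[(i)] $|q_k|^{-1}\le C$ on $\pm\Gamma$;
\item[(ii)] for $\xi\in\Sigma_0^+$ and $z\in\Sigma_l^-$, both $\|\mathsf G(\cdot,\xi)\|_{L^2(\pm\Gamma)}$ and $e^{c|z|}|q_l(z)\mathsf G(z,\xi)|$ are at most $C\Lambda(\xi)/\jb\xi$;
\item[(iii)] for $k<l$ the following are bounded by $Ce^{-c|\zeta|}$: $q_l/q_k$ on $\Sigma_l^-$ if $k\ge1$; $\Lambda q_k/q_l$ on $\Sigma_k^+$; and $\Lambda(\zeta)q_k(\zeta)q_l(-\zeta)$ on $\Sigma_k^+$ if $t_k<t_l$.
\end{itemize}
Then the integrand of the $r$-th term of the Fredholm series is at most $C^r(2r)^{r/2}\prod_{a=1}^r\jb{\zeta_a}^{-3/2}$.
\end{lem}

\begin{proof}
We have $|\zeta\pm\zeta'|^{-1}\le C\jb\zeta/\jb{\zeta'}$ wherever these factors occur. Also $\int_{\pm\Gamma}\jb z^{-1}|z-\zeta|^{-2}|dz|\le C/\jb\zeta$. Conjugate the kernel by $\mathrm{diag}(\Lambda,\Lambda^{-1})$, and apply the Cauchy--Schwarz inequality to $\mathsf E$. The entries then satisfy
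\[
|\mathsf D|\le C\jb\zeta^{-1}\jb{\zeta'}^{-1},\qquad|\mathsf M|\le C\jb\zeta^{-1}\jb{\zeta'}^{-1/2},\qquad|\mathsf E|\le C\jb\zeta^{-1/2}\jb{\zeta'}^{-1/2}.
\]
Now use \eqref{eq:had}.
\end{proof}

Write $[\zeta]=\min\{\jb\zeta,N^{1/3}\}$. In the next two lemmas $y_0$ is fixed and $N$ is large.

\begin{lem}\label{lem:q}
Let $0\le k<l\le m$. On $\Sigma(y_0)$, the functions $q^N_l/q^N_k$ on $\Sigma_l^-$ and $q^N_k/q^N_l$ on $\Sigma_k^+$ are bounded by $Ce^{-c|\zeta|[\zeta]^2}$ if $t_k<t_l$, and by $Ce^{-c|\zeta|[\zeta]}$ if $t_k=t_l$. If $t_k<t_l$, the first bound also holds for $q^N_k(\zeta)q^N_l(-\zeta)$ on $\Sigma_k^+$. Moreover $|q_k^N|^{-1}\le C$ on $\pm\Gamma$.
\end{lem}

\begin{proof}
On the imaginary axis $|q_k^N|^{-1}=|1+2\zeta/\sigma|^{j_k-i_k}\le1$. On bounded sets all the bounds follow from convergence, so let $|\zeta|$ be large. Put $f_\pm(w)=\log|(1\pm w)e^{\mp w}|$. Then
\[
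\log|q_k^N(\zeta)|=O(|\zeta|)+i_kf_-(w)-j_kf_+(w),\qquad w=2\zeta/\sigma.
\]
For $w=re^{\I\vartheta}$ we compute
\[
\partial_rf_\pm=-r\,\frac{\cos2\vartheta\pm r\cos\vartheta}{|1\pm w|^2},\qquad\partial_r(f_+-f_-)=2r^2\,\frac{\cos3\vartheta-r^2\cos\vartheta}{|1-w^2|^2}.
\]
Hence, for $|\vartheta|$ near $\pi/5$ or near $\pi/3$, we have $f_+-f_-\le-c\min\{r^3,r\}$ and $|f_\pm|\le C\min\{r^2,r\}$. In addition, $f_+\le-c\min\{r^2,r\}$ near $\pi/5$, and $-f_-\le-c\min\{r^2,r\}$ near $\pi/3$. Note that $N^{2/3}\min\{r^2,r\}\asymp|\zeta|[\zeta]$ and $N\min\{r^3,r\}\asymp|\zeta|[\zeta]^2$.

On $\Sigma_l^-$ we replace $w$ by $-w$, which exchanges $f_+$ and $f_-$. Up to $O(|\zeta|)$, each of the three logarithms is then $a_+f_+-a_-f_-$. If $t_k<t_l$, then $a_\pm=(t_l-t_k)N+O(N^{2/3})$, and the logarithm is at most $|\zeta|(C[\zeta]-c[\zeta]^2)$. If $t_k=t_l$, then $j_l-j_k\asymp N^{2/3}$. The logarithm is $(j_l-j_k)f_+$ on $\Sigma_k^+$, where the angle is near $\pi/5$, and $-(j_l-j_k)f_-$ on $\Sigma_l^-$, where it is near $\pi/3$. Both are at most $-c|\zeta|[\zeta]$.
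\end{proof}

\begin{lem}\label{lem:GN}
Let $\xi\in\Sigma_0^+$ and $z\in\Sigma_l^-$, and put $x=\Re z$. Then $\mathsf G^N(\cdot,\xi)\to\mathcal G(\cdot,\xi)$ at $z$ and in $L^2(\pm\Gamma)$, and
\[
|\mathsf G^N(z,\xi)|\le Ce^{C|\xi|[\xi]+C|x|[x]},\qquad\|\mathsf G^N(\cdot,\xi)\|_{L^2(\pm\Gamma)}\le Ce^{C|\xi|[\xi]}.
\]
\end{lem}

\begin{proof}
In case (S), $\mathsf G^N=\mathcal G$ and the bounds are clear. In case (D) put $\bar R_r=(R_r-2r)/\sigma$ and $w=2\xi/\sigma$. Then $\mathsf G^N(z,\xi)=-\int e^{-zy}\phi^N_\xi(y)dy$, where
\[
\phi_\xi^N(y)=\E\big[e^{\xi\bar R_\tau}((1-w)e^w)^\tau;\ \tau<\infty\ \big|\ \bar R_0=y\big].
\]
On $\{\tau<\infty\}$ we have $\tau\le U\ell_N$ and $\bar R_\tau\le C$. For real $\lambda\le A$, the process $\exp(\lambda\bar R_r+rf_-(2\lambda/\sigma))$ is a martingale. The bound $f_-(w)\le C\min\{|w|^2,|w|\}$ holds for all complex $w$, and it holds for $|f_-(w)|$ when $w\le\frac12$ is real. Since $\Re\xi\ge\lambda$, optional stopping gives
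\begin{equation}\label{eq:phiN}
|\phi_\xi^N(y)|\le C\exp\big(\lambda y+C|\xi|[\xi]+C|\lambda|[\lambda]\big).
\end{equation}
Take $\lambda=A$ for $y<0$ and $\lambda=\min\{x,0\}-1$ for $y>0$. This gives the first bound. The second follows in the same way, using Plancherel's theorem on the imaginary axis.

By Donsker's and Skorokhod's theorems, we may assume that the rescaled walk started at $0$ converges almost surely, uniformly on $[0,U]$, to the Brownian motion. Let $\tau(y)$ be the hitting time in \eqref{eq:Glim} for the starting point $y$, and let $\tau_N(y)$ be the discrete hitting time divided by $\ell_N$. The two parts of \eqref{eq:UC} give, for every $\epsilon>0$,
\[
\tau(y)\le\liminf_N\tau_N(y)\le\limsup_N\tau_N(y)\le\tau(y+\epsilon).
\]
As $\tau(y)$ is monotone in $y$, it is continuous off a countable set. By Fubini's theorem, for almost every $y$ we have $\tau_N(y)\to\tau(y)$ almost surely. The variable under the expectation is bounded for fixed $\xi$, so $\phi_\xi^N(y)$ converges to the expectation in \eqref{eq:Glim}. Dominated convergence, using \eqref{eq:phiN}, finishes the proof.
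\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
\emph{Opening the contours.} Fix $N$ and $y_0$. Each term of the Fredholm series is unchanged by deformations which preserve the nesting. Deform the circles around $\pm\sigma/2$ to the corresponding parts of $\Sigma(y_0)$, closed by nested vertical segments at $|\Re\zeta|=x_0+O(1)$. Take $\Lambda(\xi)=\jb\xi^{n+3}e^{s_0\Re\xi/\sigma}$. Since $s_0<s_1<\dots<s_m$, each function required to decay in Lemma~\ref{lem:dom} is bounded by a power of $|\zeta|$ times $e^{-c|\Re\zeta|}$. So that lemma applies, with constants depending on $N$ but not on $x_0$. The segments contribute $O(x_0^{-1/2})$. Hence \eqref{eq:finite} holds with the contour $\Sigma(y_0)$.

\emph{The limit $N\to\infty$.} Now take $\Lambda(\xi)=e^{C_1|\xi|[\xi]}$ with $C_1$ large. Every function in (ii) and (iii) of Lemma~\ref{lem:dom} which involves the index $0$ has $t_l>t_0$. For these, the decay $e^{-c|\zeta|[\zeta]^2}$ of Lemma~\ref{lem:q} beats both $\Lambda$ and the growth in Lemma~\ref{lem:GN}. So Lemma~\ref{lem:dom} applies uniformly in $N$ and in $\theta$. The entries converge pointwise; for $\mathsf E$ this is because each $G_p$ converges in $L^2(\pm\Gamma)$. Dominated convergence gives \eqref{eq:limit} with the contour $\Sigma(y_0)$.

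\emph{The limit $y_0\to\infty$.} Write a point of $\Sigma_l^-$ off the circle as $\zeta=-x+\I y$, so that $A-m\le x\le A+|y|/\sqrt3$. For the limit functions and $k<l$,
\[
\log|q_l/q_k|=(t_l-t_k)(\tfrac13x^3-xy^2)+(u_l-u_k)(y^2-x^2)+O(x).
\]
Let $|y|$ be large. If $t_l=t_k$, this is at most $-cy^2$. If $t_l>t_k$, it is at most $-cxy^2$, provided $A-m>2|u_l-u_k|/(t_l-t_k)$. The factor $e^{Cx^2}$ from Lemma~\ref{lem:GN} does not affect the latter bound. So Lemma~\ref{lem:dom} applies uniformly in $y_0$, and we may let $y_0\to\infty$.
\end{proof}

\section{The half-space KPZ fixed point: proof of Theorem~\ref{thm:fp}}\label{sec:fp}

Suppose first that $\hh=-\infty$ outside a bounded interval. Let $\hh_N(r/\ell_N)$ be the supremum of $\hh$ over $[r/\ell_N,(r+1)/\ell_N)$, increased to $-N$ if $r=0$ and it is smaller. Then \eqref{eq:UC} holds. We have
\[
L_{i,j}=\max_{0\le r<i}\{H_{r+1}+X((r+1,1);(i,j))\}.
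\]
By \eqref{eq:DZ} and \eqref{eq:UC}, the random vector in \eqref{eq:limit} converges in law to $(\hh(t_k,u_k))_{k\le m}$. The right side of \eqref{eq:limit} is continuous in $(S_k)$ by dominated convergence. This proves the theorem in this case.

In general let $\hh^U$ equal $\hh$ on $[0,U]$ and $-\infty$ elsewhere. As $U\to\infty$, the events for $\hh^U$ decrease to the event for $\hh$. The function $\mathcal G^U$ of $\hh^U$ is obtained from \eqref{eq:Glim} by restricting the expectation to $\{\tau\le U\}$.

For $\xi=2A+re^{\pm\I\pi/5}$ and $A\ge C_0$ we have $\Re\xi^2\ge4A^2+3Ar\ge A^2+C_0(\Re\xi+A)$. On $\{\tau<\infty\}$ we have $\mathbf B(\tau)\le C_0(1+\tau)$. Hence, for $\lambda=\pm A$,
\[
\Re\big(\xi\mathbf B(\tau)-\xi^2\tau\big)\le\lambda\mathbf B(\tau)-\lambda^2\tau+2C_0|\xi|.
\]
Since $e^{\lambda\mathbf B(v)-\lambda^2v}$ is a positive martingale,
\[
\E_x\big[|e^{\xi\mathbf B(\tau)-\xi^2\tau}|;\ \tau<\infty\big]\le e^{2C_0|\xi|-A|x|}.
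\]
So \eqref{eq:Glim} converges absolutely for $|\Re z|<A$. Moreover $\mathcal G^U(\cdot,\xi)\to\mathcal G(\cdot,\xi)$ pointwise on each $\Sigma_l^-$ and in $L^2(\pm\Gamma)$, with the bound $Ce^{2C_0|\xi|}$ in both senses. Lemma~\ref{lem:dom} applies uniformly in $U$ with $\Lambda(\xi)=e^{3C_0|\xi|}$, and the theorem follows by dominated convergence.\qed

\appendix

\section{On Pfaffians}\label{app:pf}

For a $2\times2$ matrix kernel with $K(p,p')=-K(p',p)^T$, the Fredholm Pfaffian is
\[
\pf(J-K)_{L^2(\Sigma)}=\sum_{r\ge0}\frac{(-1)^r}{r!}\int_{\Sigma^r}\pf[K(p_a,p_b)]_{a,b=1}^r\prod_{a=1}^r\dd{\zeta_a},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
It is unchanged when $K$ is multiplied on the left by $\mathrm{diag}(\Lambda(p),\Lambda(p)^{-1})$ and on the right by the same matrix at $p'$. For smooth kernels on compact contours~\cite{Ra},
\begin{equation}\label{eq:pfdet}
\pf(J-K)^2=\det(I-J^{-1}K).
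\end{equation}
If $|K_{ab}(p,p')|\le f_a(p)f_b(p')$ for $a,b\in\{1,2\}$, Hadamard's inequality gives
\begin{equation}\label{eq:had}
\big|\pf[K(p_a,p_b)]_{a,b=1}^r\big|\le(2r)^{r/2}\prod_{a=1}^rf_1(p_a)f_2(p_a).
\end{equation}
We also use the following case of the minor summation formula (see~\cite{St,Ra}), valid when the sums converge absolutely:
\begin{equation}\label{eq:minor}
\sum_{y_1>\dots>y_{2n}}\prod_{r=1}^nc^{y_{2r-1}-y_{2r}-1}\det[f_r(y_p)]=\pf\Big[\sum_{y>y'}c^{y-y'-1}\big(f_r(y)f_{r'}(y')-f_{r'}(y)f_r(y')\big)\Big]_{r,r'=1}^{2n}.
\end{equation}

\section{Multi-time formula for geometric weights}\label{app:geom}

Fix $b>1$ and $0<c<1$. The variables $\omega_{i,j}$, $j\le i\le n$, now take values in $\Z_{\ge0}$. A value $\omega$ has weight $b^{2\omega}$ off the diagonal and $(bc)^\omega$ on it. The thresholds $s_k$ and the initial data are integers. In this appendix we assume that \emph{the last point is $(i_m,j_m)=(n,n)$}. The last constraint then bounds every $\omega_{i,j}$, so the total weight of the event is finite. Signs depending only on $n$ are ignored.

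\paragraph{Signatures.} Let $\Sg_r=\{\lambda\in\Z^r:\lambda_1\ge\dots\ge\lambda_r\}$, $|\lambda|=\sum_p\lambda_p$ and $\alt\lambda=\lambda_1-\lambda_2+\lambda_3-\cdots$. For $\mu\in\Sg_{r-1}$ and $\lambda\in\Sg_r$ we write $\mu\prec\lambda$ if $\lambda_1\ge\mu_1\ge\lambda_2\ge\dots\ge\mu_{r-1}\ge\lambda_r$. Let $F\ge0$ be a function of the passage times $x_j\le\dots\le x_n$ in row $j$. Define a function on $\Sg_{n+j}$ by
\[
\mathcal T_jF(\lambda)=\sum_{\lambda^j\prec\dots\prec\lambda^n=\lambda}c^{\alt\lambda^j}\,b^{|\lambda|-|\lambda^j|}\,F(\lambda_1^j,\dots,\lambda_1^n),\qquad\lambda^i\in\Sg_{i+j}.
\]
For $j=0$ the first argument is absent. Let $\mathcal P_jF$ be the function of row $j-1$ obtained by summing $F$ over the $\omega_{i,j}$ in row $j$, with their weights.

\begin{lem}\label{lem:row}
For $1\le j\le n$ and $\lambda\in\Sg_{n+j-1}$,
\[
\mathcal T_{j-1}\mathcal P_jF(\lambda)=(1-c/b)(1-b^{-2})^{n-j}\sum_{\nu\succ\lambda}b^{|\nu|-|\lambda|}\,\mathcal T_jF(\nu).
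\]
\end{lem}

\begin{proof}
We use the RSK local rule (see e.g.~\cite{BBNV}), with one extra coordinate. Fix $\lambda,\lambda'\in\Sg_r$. The signatures $\nu\succ\lambda,\lambda'$ are in bijection with the triples $(\mu,\omega,\omega')$, where $\mu\prec\lambda,\lambda'$ and $\omega,\omega'\in\Z_{\ge0}$, through
\begin{equation}\label{eq:rsk}
\nu_1=\lambda_1\vee\lambda_1'+\omega,\qquad\nu_{p+1}=\lambda_p\wedge\lambda_p'+\lambda_{p+1}\vee\lambda_{p+1}'-\mu_p,\qquad\nu_{r+1}=\lambda_r\wedge\lambda_r'-\omega',
\end{equation}
with $1\le p<r$. We have $|\nu|+|\mu|=|\lambda|+|\lambda'|+\omega-\omega'$, so
\[
b^{2|\nu|-|\lambda|-|\lambda'|}=b^{|\lambda|+|\lambda'|-2|\mu|}\,b^{2\omega}\,b^{-2\omega'}.
\]
If $\lambda=\lambda'$ and $r$ is odd, then also $\alt\nu=\alt\mu+\omega+\omega'$, so
\[
c^{\alt\nu}b^{|\nu|-|\lambda|}=c^{\alt\mu}b^{|\lambda|-|\mu|}\,(bc)^\omega\,(c/b)^{\omega'}.
\]
The sum in the lemma runs over $\nu^j\prec\dots\prec\nu^n\succ\lambda^n=\lambda$. For $i=n,\dots,j+1$ in turn, apply the bijection to $\nu^i\succ\nu^{i-1},\lambda^i$, and call the new signature $\lambda^{i-1}$. Then apply it to $\nu^j\succ\lambda^j$ with $\lambda=\lambda'=\lambda^j$. The first equation in \eqref{eq:rsk} is the LPP recursion. Summing over the variables $\omega'$ gives the constant.
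\end{proof}

\paragraph{Constraints.} We identify functions on $\Sg_r$ with antisymmetric functions of the particle positions $y_p=\lambda_p+r-p$. Let $e_y$ be the indicator of $y\in\Z$, and let $e_\mu$ be the wedge product corresponding to the signature $\mu$. For an operator $\mathsf A$ on $\ell^\infty(\Z)$, write $\mathsf A^\otimes$ for $\mathsf A$ applied in every variable. Let
\[
Be_y=\sum_{y'\le y}b^{y'-y}e_{y'},\qquad\text{so that}\quad B^{-1}e_y=e_y-b^{-1}e_{y-1}.
\]
Both operators are bounded because $b>1$. If $\mu\in\Sg_r$ and $x\ge\mu_1$, then
\begin{equation}\label{eq:wedge}
\Big(\lambda\mapsto\Id_{[\lambda_1=x]}\Id_{[\mu\prec\lambda]}\,b^{|\lambda|-|\mu|}\Big)=b^x\,e_{x+r}\wedge B^\otimes e_\mu .
\end{equation}
Indeed, for decreasing sequences, $\det[\Id_{[y_p'\le y_{p'}]}]$ is the indicator that $y_{p+1}<y_p'\le y_p$ for all $p$, where $y_{r+1}=-\infty$.

\begin{lem}\label{lem:charge}
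Let $1\le j\le i\le n$ and $\mathsf A=B^{n-i}\,\theta^{\Id_{[y\ge s+i+j]}}B^{i-n}$. If $\mathcal T_jF$ is bounded, then
\[
\mathcal T_j(\Id_{[x_i\le s]}F)=\oint\dd\theta\frac{\theta^{i-n-1}}{1-\theta}\,\mathsf A^\otimes\mathcal T_jF .
\]
\end{lem}

\begin{proof}
By dominated convergence it suffices to treat the part of $\mathcal T_jF$ in which $\lambda^i=\mu$ and $x_{i+1},\dots,x_n$ are fixed. Put $r=i+j$. By \eqref{eq:wedge}, this part is a multiple of
\[
(B^{n-i})^\otimes\big(f_{n-i}\wedge\dots\wedge f_1\wedge e_\mu\big),\qquad f_p=B^{-p}e_{x_{i+p}+r+p-1}.
\]
The rightmost particle of $\mu$ is at $\mu_1+r-1$, and every $f_p$ is supported in $[\mu_1+r-1,\infty)$. Let $Q$ be the number of particles in $[s+r,\infty)$. On the support of $f_{n-i}\wedge\dots\wedge f_1\wedge e_\mu$ we therefore have $Q\le n-i$ if $\mu_1\le s$, and $Q>n-i$ if $\mu_1>s$. Finally, $\oint\dd\theta\,\theta^{Q+i-n-1}/(1-\theta)=\Id_{[Q\le n-i]}$.
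\end{proof}

\paragraph{Initial data.} Let $\oint_\infty$ denote integration over a large circle, and put
\[
Q_j(Z)=\big(1-1/(bZ)\big)^n(Z-b)^{-j}.
\]
Given rational functions $\varphi^{(1)},\dots,\varphi^{(n)}$, let $f_r(y)=\oint_\infty\dd Z\,Z^yQ_0\varphi^{(r)}$. These functions vanish for $y\ll0$. They define a signed measure $\mathsf m$ on initial data $x_1\le\dots\le x_n$ by
\begin{equation}\label{eq:m}
\sum_x\mathsf m(x)F(x)=\sum_{\lambda\in\Sg_n}\det[f_r(y_p)]\,\mathcal T_0F(\lambda).
\end{equation}

\begin{lem}\label{lem:init}
{\rm(D)} If $\varphi^{(r)}=(bZ)^{-H_r}(Z-1/b)^{-r}$ with $H_1\le\dots\le H_n$, then $\mathsf m$ is the unit mass at $H$.

{\rm(S)} Let $d>0$, let $b$ be generic, and set
\[
G(Z)=\frac{Z-c}{Z-d}\cdot\frac Z{Z-1/d},\qquad\varphi^{(r)}=\frac{G(Z)}{G(1/b)}(Z-1/b)^{-r},\qquad\varrho=\frac{1-bd}{1-bc}.
\]
Then $\mathsf m$ is the image under $H_i=\max\{H_{i-1},X_i\}+E_i'$, $H_0=0$, of the following weights. Each $E_i'\ge0$ has weight $(1-b/d)(b/d)^{E_i'}$. A sequence $0\le X_1\le\dots\le X_n$ with exactly $K$ zeros has weight $(1-\varrho)\varrho^K(1-bd)^{n-K}(bd)^{X_n-1}$ if $K<n$, and $\varrho^n$ if $K=n$.
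\end{lem}

\begin{proof}
(D) The transpose $B^T$ multiplies the integrand of $f_r$ by $(1-1/(bZ))^{-1}$. So \eqref{eq:wedge} gives a determinant of the type in~\cite{DW}:
\[
\mathsf m(x)=b^{\sum_i(x_i-H_i)}\det\Big[\oint_\infty\dd Z\,Z^{x_i-H_r-1}(Z-1/b)^{i-r}\Big]_{i,r=1}^n.
\]
A nonzero entry requires $x_i>H_r$ if $i<r$, and $x_i\le H_r$ if $i\ge r$. Suppose a permutation $\varpi$ other than the identity contributes, and let $i$ be the least index it moves. Then $x_i>H_{\varpi(i)}\ge H_i\ge x_{\varpi^{-1}(i)}\ge x_i$, which is absurd. The diagonal entries are $\Id_{[x_i=H_i]}$.

(S) Keep first only the factor $(Z-c)/(Z-d)=\sum_{r\ge0}\mathsf h_rZ^{-r}$, where $\mathsf h_r=d^r(1-c/d)$ for $r\ge1$. After row operations the determinant in \eqref{eq:m} is $\det[\mathsf h_{\lambda_p-p+r}]$. Subtract from each column $d$ times the previous one. This shows that the determinant equals $1$ for $\lambda=0$, equals $\mathsf h_{\lambda_1}(-c)^k$ for a hook $\lambda=(\lambda_1,1^k)$, and vanishes otherwise.

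The chains in $\mathcal T_0$ are semistandard tableaux, and $x$ determines their first row. If $x$ has $K<n$ zeros, the corner entry is $K+1$, and the rest of the first column is any subset of $\{K+2,\dots,n\}$. Hence $\mathsf m(x)=(bd)^{x_n}(1-c/d)(1-bc)^{n-K-1}$, and $\mathsf m(0)=1$. Multiplying by $\varrho^n$ gives the stated weights of $X$.

The second factor of $G$ replaces the determinant by its sum over $\lambda$ against $d^{|\lambda|-|\nu|}$, where $\nu\in\Sg_n$ and $\nu_p\ge\lambda_p\ge\nu_{p+1}$. Repeat the proof of Lemma~\ref{lem:row}, using \eqref{eq:rsk} with $\lambda_r'=-\infty$ and without the last equation. This shows that the second factor acts on $\mathsf m$ as the step $X\mapsto H$ with weights $(b/d)^{E_i'}$. Finally $G(1/b)^{-n}=\varrho^n(1-b/d)^n$.
\end{proof}

\paragraph{The Pfaffian.} Let $q_k=Z^{s_k+j_k}(Z-1/b)^{i_k}(Z-b)^{-j_k}$. Let $\pi$ denote the sum of all principal parts, and let $\pi_-(q_k\chi)$ be the principal part at $b$. Given a pair $(\varphi_0,\chi)$, define $\varphi=\varphi_m$ by the recursion \eqref{eq:rec}, and set
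\begin{equation}\label{eq:fdisc}
f(y)=\oint_\infty\dd Z\,Z^yQ_n\varphi+\oint_b\dd Z\,Z^yQ_n\chi .
\end{equation}

\begin{prop}\label{prop:geom}
Let $f_1,\dots,f_{2n}$ be the functions \eqref{eq:fdisc} of the pairs $(\varphi^{(r)},0)$, $1\le r\le n$, and of the pairs $(0,Z^n(Z-b)^{j-1}(Z-1/b)^{-n})$, $1\le j\le n$. For the initial measures of Lemma~\ref{lem:init}, the total weight of $\bigcap_k\{L_{i_k,j_k}\le s_k\}$ is
\[
(1-c/b)^n(1-b^{-2})^{n(n-1)/2}\oint\prod_{k=1}^{m-1}\dd{\theta_k}\frac{\theta_k^{i_k-n-1}}{1-\theta_k}\ \mathrm{Pf},
\]
where $\mathrm{Pf}$ is the right side of \eqref{eq:minor}.
\end{prop}

\begin{proof}
Let $I_j$ be the indicator of the constraints in row $j$. Put $F_n=I_n$ and $F_{j-1}=I_{j-1}\mathcal P_jF_j$. The total weight is \eqref{eq:m} with $F=F_0$.

Each $\mathcal T_jF_j$ is bounded and vanishes for $\lambda_1>s_m$. This is clear for $j=n$. It is preserved by the sum in Lemma~\ref{lem:row}, since $b>1$ and $|\nu|-|\lambda|=\nu_1-\sum_p(\lambda_p-\nu_{p+1})$. So Lemmas~\ref{lem:row} and~\ref{lem:charge} express $\mathcal T_0F_0$ as a product of operators applied to $\mathcal T_n1=c^{\alt\lambda}$. The $\theta_m$-integral simply sets $\theta_m=0$.

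We move these operators, one at a time, onto the determinant in \eqref{eq:m}. All functions which appear decay exponentially at $-\infty$, so Fubini's theorem applies. An operator $\mathsf A^\otimes$ replaces each $f_r$ by $\mathsf A^Tf_r$. For the row operator, telescoping gives
\[
\sum_{\lambda\prec\nu}b^{|\nu|-|\lambda|}\det[f_r(y_p(\lambda))]=\det\big[f_1^*(y_p(\nu)),f_2^*(y_p(\nu)),\dots,b^{y_p(\nu)}\big],
\]
where $f^*$ is any solution of $f^*(y+1)-bf^*(y)=f(y)$. After $n$ rows there are $2n$ functions, and \eqref{eq:minor} gives a Pfaffian.

It remains to identify these functions. In row $j$ each has the form \eqref{eq:fdisc} with $Q_j$ in place of $Q_n$. The passage from $f$ to $f^*$ turns $Q_{j-1}$ into $Q_j$. The function $b^y$ added in row $j$ corresponds to the $j$-th pair $(0,\chi)$ in the statement; in earlier rows this pair gives zero and is unchanged by \eqref{eq:rec}. For the constraint at $(i_k,j_k)$, note that
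\[
\big((B^T)^{n-i_k}f\big)(y+s_k+i_k+j_k)=\oint_\infty\dd Z\,Z^yq_k\varphi_{k-1}+\oint_b\dd Z\,Z^yq_k\chi .
\]
Multiplying by $\Id_{[y\ge0]}$ gives $\oint_\infty\dd Z\,Z^y[\pi(q_k\varphi_{k-1})+\pi_-(q_k\chi)]$. Hence $\mathsf A^T$ acts by \eqref{eq:rec}.
\end{proof}

\section{From geometric to exponential weights: proof of Proposition~\ref{prop:pf}}\label{app:exp}

Until the last step we still assume that the last point is $(n,n)$.

\paragraph{A free parameter.} By lack of memory, the sequence $X_1,\dots,X_n$ in \eqref{eq:stat} has $K<n$ zeros with probability $(1-\varrho)\varrho^K$ and $n$ zeros with probability $\varrho^n$, where $\varrho=(\frac12+\beta)/(\frac12+\alpha)$. After its zeros it has independent $\Exp(\frac12+\beta)$ increments. In all densities of the model replace $\frac12$ by a parameter $a$, so that the bulk rate is $2a$. Let $P(a)$ be the integral of the resulting weight over our event. The event is bounded, so $P(a)$ is meromorphic in $(a,\alpha,\beta)$, and $P(\frac12)$ is the desired probability.

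We use \eqref{eq:basis} and \eqref{eq:rec} for general $a$, with $q_k=e^{s_kz}(z-a)^{i_k}(z+a)^{-j_k}$. Constant factors in $q_k$ do not affect $\varphi$. Put $\tilde q=(z-a)^n(z+a)^{-n}$ and $\chi_j=(z+a)^{j-1}(z-a)^{-n}$.

\paragraph{The exponential limit.} Let $a<0<\alpha$ be generic. In Appendix~\ref{app:geom} take
\[
b=e^{-\epsilon a},\qquad c=e^{-\epsilon\alpha},\qquad d=e^{-\epsilon\beta},
\]
with thresholds $\lfloor s_k/\epsilon\rfloor$ and, in case (D), initial data $\lfloor H_i/\epsilon\rfloor$. By Lemma~\ref{lem:init}, the total weight multiplied by $(1-b^2)^{n(n-1)/2}(1-bc)^n$ is a Riemann sum for $P(a)$.

In \eqref{eq:fdisc}, each summand of $Q_n\varphi$ is a power of $Z$ times a rational function which vanishes at infinity and is regular at $0$. Its contribution to $f$ is the indicator of a half-line times a sum of residues. Substitute $Z=e^{\epsilon z}$. These residues, and the principal parts in \eqref{eq:rec}, become integrals over fixed contours in $z$, so they converge as $\epsilon\to0$. Thus $\epsilon^{r-1}f_r(\lfloor y/\epsilon\rfloor)$ and $\epsilon^{n-j}f_{n+j}(\lfloor y/\epsilon\rfloor)$ converge, for almost every $y$, to the functions
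\begin{equation}\label{eq:fcont}
f(y)=\int_{C+\I\R}\dd z\,e^{zy}\tilde q\varphi+\oint_{-a}\dd z\,e^{zy}\tilde q\chi\qquad(C\text{ large})
\end{equation}
of the pairs $(\varphi^{(r)},0)$ and $(0,\chi_j)$. They are dominated by $Ce^{|a|y/2}\Id_{[y\le s_m+1]}$. The Pfaffian in Proposition~\ref{prop:geom} has order $\epsilon^{-n(n+1)}$, and the prefactors have order $\epsilon^{n(n+1)}$. We obtain
\begin{equation}\label{eq:Pa}
P(a)=\pm(2a)^{n(n-1)}(\alpha^2-a^2)^n\oint\prod_{k=1}^{m-1}\dd{\theta_k}\frac{\theta_k^{i_k-n-1}}{1-\theta_k}\ \pf\big[\mathcal B(f_r,f_{r'})-\mathcal B(f_{r'},f_r)\big],
\end{equation}
where $\mathcal B(f,f')=\iint_{y>y'}e^{-\alpha(y-y')}f(y)f'(y')\,dy\,dy'$.

\paragraph{Analytic continuation.} The function $f$ vanishes for $y>s_m$, and the first term of \eqref{eq:fcont} vanishes for $y<y_*$, for some $y_*$. The Laplace transform of $f\Id_{[y>y_*]}$ is entire, and it equals $\tilde q\varphi+\Xi$, where
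\[
\Xi(z)=\oint_{-a}\dd{z'}\,\frac{\tilde q(z')\chi(z')e^{(z'-z)y_*}}{z-z'}.
\]
The transform of $f\Id_{[y<y_*]}$ is $-\Xi$ for $\Re z<-a$. So $f$ has transform $\tilde q\varphi$ there. Moreover the only pole of $\tilde q\varphi$ is $-a$, and $\tilde q(\varphi+\chi)$ is analytic at $-a$. As $\tilde q(z)\tilde q(-z)=1$, Plancherel's theorem gives
\[
\mathcal B(f,f')=\int_{\I\R}\dd z\,\frac{\varphi(z)\varphi'(-z)}{\alpha-z}.
\]
The integrand is $O(|z|^{-3})$ on the imaginary axis. Its poles are $a$, to the left of the contour, and $-a$ and $\alpha$, to the right. Keeping each pole on its side continues $\mathcal B$, and with it \eqref{eq:Pa}, meromorphically in $(a,\alpha,\beta)$.

At $a=\frac12$ and $\alpha>-\kappa$ the continued integral is $\int_\Gamma+\oint_a-\oint_{-a}$. Near $-a$ we may replace $\varphi(z)$ by $-\chi(z)$. In the integral around $a$ we substitute $z\to-z$ and do the same with $\varphi'$. This gives
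\[
\mathcal B(f,f')=\int_\Gamma\dd z\,\frac{\varphi(z)\varphi'(-z)}{\alpha-z}+\oint_{-a}\dd z\Big[\frac{\chi(z)\psi'(-z)}{\alpha-z}+\frac{\chi'(z)\psi(-z)}{\alpha+z}\Big].
\]
Its antisymmetrization is the form $\Omega$ of \eqref{eq:forms}, by Lemma~\ref{lem:G} and the identity $h=\frac1{\alpha-z}-\frac1{\alpha+z}$.

The pairing under $\Omega_0$ of the $\chi_j$ with the $(z-a)^{-r}$ is triangular, with diagonal entries $\pm(2a)^{1-n}(\alpha^2-a^2)^{-1}$. So the constant in \eqref{eq:Pa} is $\pm1/\pf\Omega_0$. This proves the proposition when the last point is $(n,n)$, up to a sign depending only on $n$.

\paragraph{Removing the last point.} For a general chain, append the point $(n,n)$ with a threshold $s\to\infty$. Since $i_m=n$, the $\theta_m$-integral sets $\theta_m=0$. By \eqref{eq:rec}, the only pole of $q_m\varphi_m$ is then $-\frac12$. The same is therefore true of $w_{m+1}$, whose coefficients are $O(s^Ce^{-s/2})$. We have $|q_{m+1}|^{-1}\le Ce^{\kappa s}$ on $\pm\Gamma$, with $\kappa<\frac12$, and $\pi_+(w_{m+1}/q_{m+1})\to0$. So the contribution of $w_{m+1}$ to $\Omega$ vanishes in the limit.

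To fix the sign, apply this with no constraint other than the appended one, and with $H=0$. In the limit the probability is $1$ and $\varphi=\psi=w_0$. The forms $\Omega$ and $\Omega_0$ both vanish on the $\chi\chi$ block and differ only on the $w_0w_0$ block. Hence $\pf\Omega=\pf\Omega_0$, and the sign is $+$.\qed

\section{On the half-space Airy stat field}\label{app:tight}

The limits in \eqref{eq:limit} form a consistent family of distribution functions as soon as each coordinate is tight. So let $m=1$ in case (S).

Since $H\ge0$, we have $L_{i,j}\ge X((1,1);(i,j))$. The lower tail is therefore tight by \eqref{eq:DZ}.

For the upper tail we show that the Pfaffian tends to $1$ as $S=S_1\to\infty$. We may assume $A\ge4\kappa$. The dependence on $S$ is through $q_1$. We have $|e^{S\zeta}|\le e^{\kappa S}$ on $\Sigma_1^-$, $|e^{-Sz}|\le e^{\kappa S}$ on $\pm\Gamma$, and $|e^{-S\xi}|\le e^{-8\kappa S}$ on $\Sigma_0^+$. In the proof of Lemma~\ref{lem:dom}, multiply $\Lambda$ by $e^{2\kappa S}$ on $\Sigma_1^-$ and by $e^{4\kappa S}$ on $\Sigma_0^+$. Every entry of the conjugated kernel then obeys its bound for $S=0$, multiplied by $e^{-\kappa S}$. Hence $\pf(J-\mathcal K)\to1$, and Definition~\ref{def:field} makes sense.

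\end{document}
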